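\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda_{\mathrm a}}
\newcommand{\Le}{\Lambda_{\mathrm e}}
\newcommand{\ON}{O(N^{-\infty})}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}

\title{Normal modes and wave attractors of rotating gas planets: the spectral type of the inertial band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
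We determine the nature of the essential spectrum of a rotating, compressible, neutrally buoyant gas planet that is axisymmetric and strictly convex. For every rotation rate, the absolutely continuous spectrum is the closure of the set of frequencies at which the rays have hyperbolic attractors. For almost every rotation rate, with the background held fixed, the rest of the spectrum is pure point. In particular, the normal modes of a spheroidal planet with arbitrary smooth density and sound speed are complete for almost every rotation rate. The main tools are orthogonal polynomials on the ball, a level repulsion estimate and a Mourre estimate.
\end{abstract}

\section{Introduction}

We determine the spectral type of the oscillations of a gas planet rotating at rate $\Omega$. The planet is inviscid, compressible and neutrally buoyant, as a fully convective giant is usually taken to be. It is axisymmetric and strictly convex. Its density may be positive at the surface (a truncated planet) or vanish there like a power of the depth. Outside the inertial band of frequencies $|\omega|\le 2\Omega$ the spectrum is discrete, while the band itself is essential spectrum. The question is whether the band is made of normal modes, in which every motion can be expanded, or is continuous. Such expansions are the standard tool in planetary seismology and in the theory of tides.

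For a homogeneous incompressible fluid in an ellipsoid the answer is known. The modes are polynomials and go back to Bryan \cite{Bryan}. Their completeness was proved by Backus and Rieutord \cite{BR} and Ivers \cite{Ivers}; see also Colin de Verdi\`ere and Vidal \cite{CV}. Wu \cite{Wu} separated variables, in the anelastic approximation, for the densities $(1-|x|^2)^\beta$. A general density destroys this structure, and so does compressibility. Inertial modes of polytropes have been computed, for example by Lockitch and Friedman \cite{LF}, but they are embedded in a dense spectrum and the computations do not show that they exist. Ivanov and Papaloizou \cite[Section 2.5]{IP} describe the accepted belief, referring to Wood: periodic and ergodic rays should give normal modes, attractors should give continuous spectrum, and so a coreless sphere or ellipsoid should have a basis of normal modes whatever its density.

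Rigorous work on this belief has mostly concerned the planar equation with constant coefficients, beginning with John \cite{John} and Ralston \cite{Ralston}. Dyatlov, Wang and Zworski \cite{DWZ} proved absolute continuity in the presence of hyperbolic attractors, following work of Colin de Verdi\`ere and Saint-Raymond \cite{CS} on closed surfaces. For ergodic rays, Li \cite{Li} and Colin de Verdi\`ere and Li \cite{CL} showed that spectral measures are very small near Diophantine frequencies. In that planar model an ergodic frequency is never an eigenfrequency. For the full acousto-gravitational system, de Hoop, Holman and Iantchenko \cite{HHI} computed the essential spectrum of a truncated planet as a set. They obtained a resolution of the identity for the acoustic part and left the dynamics and the attractors open.

Here, we establish the expected picture for that system when the Brunt--V\"ais\"al\"a frequency vanishes. Theorem~\ref{thm:main} shows, for every rotation rate, that the attractor frequencies carry all of the absolutely continuous spectrum and are filled by it. For almost every rotation rate it shows that the remaining spectrum is pure point, with smooth modes whose frequencies are dense among the ergodic ones. In the second statement the background is held fixed while the Coriolis parameter varies, as in the spherical model of \cite{IP}. To our knowledge, this is the first completeness theorem for inertial modes that does not rely on an exactly solvable model. Neither the rotation nor the variation of the density is assumed small.

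The main difficulty is the ergodic part. For almost every ergodic frequency, John's change of variables maps the planet to a ball, where the operator is almost diagonal in the degree of orthogonal polynomials. Every dyadic range of degrees then contains a long nonresonant stretch, which acts like the barriers of Simon and Spencer \cite{SS} and Kirsch, Molchanov and Pastur \cite{KMP}. Null sets of frequencies are discarded by spectral averaging, as in Simon and Wolff \cite{SW}. It remains to exclude resonant tunnelling through infinitely many barriers. We show that, for almost every $\Omega$, very accurate quasimodes with a common frequency must store the same fraction of their energy as potential energy. This fraction tends to zero for short waves, so the quasimodes cannot escape to small scales. For the attractor part we use a Mourre estimate, as in \cite{CS}, with a vector field of the kind used for complex deformations by J\'ez\'equel and Wang \cite{JW}.

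\section{Acousto-gravitational system and self-adjoint formulation}\label{sec:system}

Let $M\subset\RR^3$ be a compact convex body whose boundary is smooth and has positive Gauss curvature. We assume that $M$ and all coefficients are invariant under rotations about the $z$ axis, and use cylindrical coordinates $(s,\phi,z)$. Smooth always means $C^\infty$ up to the boundary. Let $d$ be a smooth defining function of $M$, positive inside, and $\mathbf n$ the outward normal. The density $\rho_0$, sound speed $c$ and effective gravity $g_0'$ satisfy the condition of neutral buoyancy, $c^2\nabla\rho_0=\rho_0g_0'$. Our first hypothesis is the following.

\begin{itemize}
\item[(H1)] For some $\beta\ge0$, $\rho_0/d^\beta$ is smooth and positive. If $\beta=0$, then $c^2$ is smooth and positive, and $g_0'=-g\mathbf n$ on $\partial M$ with $g>0$. If $\beta>0$, then $c^2/d$ is smooth and positive.
\end{itemize}

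We introduce the measure and the bounded operator on $L^2(\mu)$
\[
\mathrm d\mu=\frac{\rho_0}{c^2}\dd x+\frac{\rho_0}{g}\dd S,\qquad
\mathcal G\eta(x)=G\int\frac{\eta(x')}{|x-x'|}\dd\mu(x'),
\]
where the surface term is present only if $\beta=0$. Given a displacement $u$, set $\eta=-c^2\rho_0^{-1}\nabla\cdot(\rho_0u)$ in the interior and, if $\beta=0$, $\eta=g\,u\cdot\mathbf n$ on $\partial M$. Then $\eta\dd\mu$ is the perturbation of the mass, and the system of \cite{HHI} becomes
\begin{equation}\label{eq:system}
\partial_t^2u+2\Omega\,e_z\times\partial_tu=-\nabla(\eta-\mathcal G\eta),\qquad
\int\eta\bar\varphi\dd\mu=\int_M\rho_0\,u\cdot\nabla\bar\varphi\dd x
\end{equation}
for all smooth $\varphi$. For $\beta=0$, the free surface condition $\nabla\cdot u|_{\partial M}=0$ says that the boundary part of $\eta$ is the trace of its interior part. Our second hypothesis concerns self-gravity.

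\begin{itemize}
\item[(H2)] Either $\mathcal G$ is dropped (the Cowling approximation), or $\beta$ is an integer and the planet is secularly stable: $1-\mathcal G$ is coercive on the orthogonal complement in $L^2(\mu)$ of the affine functions.
\end{itemize}

In the first case let $\mathcal E=1$. In the second let $\mathcal E=1-\mathcal G+C_0\Pi_{\rm aff}$, where $\Pi_{\rm aff}$ projects onto the affine functions and $C_0$ is so large that $\mathcal E$ is coercive. The added term does not affect motions that preserve the mass and the centre of mass; see Appendix~\ref{app}.

Let $H=L^2(\rho_0\dd x)^3$, and let $K$ be $L^2(\mu)$ with the inner product $\langle\mathcal E^{-1}\cdot,\cdot\rangle_{L^2(\mu)}$. Let $V\subset K$ be the domain of the closure of $\nabla:C^\infty(M)\subset K\to H$, with the graph norm. The injection $V\hookrightarrow K$ is compact by Lemma~\ref{lem:ball} below. For $U=(\partial_tu,\ii\mathcal E\eta)$, equation \eqref{eq:system} reads $\partial_tU=2\ii\Omega AU$, where
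\begin{equation}\label{eq:A}
A=\begin{pmatrix}R&\eps\nabla\\ \eps\nabla^*&0\end{pmatrix},\qquad R=\ii\,e_z\times,\qquad\eps=\frac1{2\Omega}.
\end{equation}
The operator $A$ is self-adjoint on the energy space $\mathcal H=H\oplus K$. Its eigenfunctions are the normal modes, and a point $\lambda$ of its spectrum corresponds to the frequency $\omega=2\Omega\lambda$. The Hermitian matrix $R$ has eigenvalues $0,\pm1$.

Rotations about the axis split $\mathcal H$ into invariant sectors, labelled by the azimuthal number $m\in\mathbb Z$. \emph{Unless stated otherwise we fix $m$ and restrict all spaces and operators to that sector.} The map $(v,p)\mapsto(\bar v,-\bar p)$ reverses the signs of $m$ and $A$, so it is enough to study $\lambda\ge0$.

Put $\mathcal F=H\oplus V\supset D(A)$ and regard $A$ also as a bounded map $\mathcal F\to\mathcal F^*$. For $\zeta\ne0,\pm1$ define maps $V\to V^*$ by
\[
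Q(\zeta)=\nabla^*(R-\zeta)^{-1}\nabla,\qquad T(\zeta)=Q(\zeta)+\eps^{-2}\zeta .
\]
We write $Q(\zeta)[p]$ and $T(\zeta)[p]$ for their quadratic forms. Eliminating the velocity gives
\begin{equation}\label{eq:lift}
(A-\zeta)U_\zeta(p)=\big(0,-\eps^2T(\zeta)p\big),\qquad U_\zeta(p):=\big(-\eps(R-\zeta)^{-1}\nabla p,\ p\big).
\end{equation}
For nonreal $\zeta$ the imaginary part of $T(\zeta)$ is coercive up to sign, so $T(\zeta)$ and $A-\zeta:\mathcal F\to\mathcal F^*$ are invertible. For real $|\zeta|>1$ the matrix $R-\zeta$ is definite and $T(\zeta)$ is Fredholm. By analytic Fredholm theory, the spectrum of $A$ outside $[-1,1]$ is discrete.

Now let $\lambda=\cos\vartheta$ with $0<\vartheta<\pi/2$. On the meridional section $D=M\cap\{x_2=0\}$, where $s=x_1$ takes both signs, we use the characteristic coordinates
\[
\ell^\pm=z\pm s\tan\vartheta .
\]
By a \emph{potential} we mean a form $\int a|p|^2\dd\mu$ with $a$ real, smooth and axisymmetric. If $\beta=0$, the interior and boundary parts of $a$ are two unrelated smooth functions. Let $p=P(s,z)e^{\ii m\phi}$ be smooth and put $P_\pm=\partial P/\partial\ell^\pm$. Since $(R-\lambda)^{-1}$ is $(R+\lambda)/(1-\lambda^2)$ on horizontal vectors and $-1/\lambda$ on vertical ones,
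\[
Q(\lambda)[p]=\frac{\lambda}{1-\lambda^2}\int_M\Big(|\partial_sP|^2-\tan^2\vartheta\,|\partial_zP|^2+\frac{m^2}{s^2}|P|^2+\frac{m}{\lambda s}\partial_s|P|^2\Big)\rho_0\dd x .
\]
An integration by parts in $s$ turns the last term into a potential. Hence $Q(\lambda)[p]$ is the sum of a potential and
\begin{equation}\label{eq:S}
S[P]=\int_{D\cap\{s>0\}}\Big(-\re P_+\overline{P_-}+\frac{m^2|P|^2}{(\ell^+-\ell^-)^2}\Big)\varrho\dd\ell^+\mathrm d\ell^-,\qquad\varrho=k_\lambda\,s\rho_0,
\end{equation}
with a constant $k_\lambda>0$.

We will often use Markov's inequality on a convex body. For a polynomial $q$ of degree at most $n\ge1$ it gives
\begin{equation}\label{eq:markov}
\|q\|_{C^j}\le C_jn^{2j}\|q\|_\infty,\qquad\|q\|_\infty\le Cn^{C}\|q\|_K .
\end{equation}
The second bound follows from the first, because $|q|\ge\frac12\|q\|_\infty$ within distance $n^{-2}/C$ of its maximum.

\section{Rays and decomposition of the inertial band}\label{sec:rays}

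The rays of frequency $\lambda$ are the level lines of $\ell^\pm$ in $D$. Parametrize $\partial D$ by the angle $y$ of its outward normal $(\sin y,\cos y)$. Let $\iota(y)=-y$ be the reflection in the axis. Let $\gamma$ be the involution of $\partial D$ that exchanges the two ends of each chord $\ell^+=\mathrm{const}$. The map
\[
b=b_\vartheta=\gamma\circ\iota
\]
is an orientation preserving diffeomorphism with $\iota b\iota=b^{-1}$. Its square is the chess billiard map of \cite{DWZ}.

The direction of the chord from $y$ to $y'$, understood as the tangent if $y=y'$, is smooth and has positive derivative in $y'$. Hence $b_\vartheta(y)$ is smooth on $0\le\vartheta\le\pi/2$ and $\partial_\vartheta b_\vartheta>0$. We lift $b_\vartheta$ to $\RR$ so that $b_\vartheta(-\vartheta)=\vartheta$, and write
\[
\rot(b_\vartheta)=\lim_{k\to\infty}b_\vartheta^k(y)/k=:2\theta(\vartheta).
\]
The function $\theta$ is continuous and nondecreasing, with $\theta(0)=0$ and $\theta(\pi/2)=\pi/2$. For the unit disc, $\gamma(y)=2\vartheta-y$ and $\theta=\vartheta$.

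The function $\ell^+|_{\partial D}$ has two critical points, both nondegenerate. By Whitney's theorem on even functions, a smooth $\gamma$-invariant function on $\partial D$ is therefore a smooth function of $\ell^+$. By the same theorem, a smooth function on $D$ that is even in $s$ defines a smooth axisymmetric function on $M$.

\begin{definition}
The set $\La$ of attractor frequencies consists of those $\lambda=\cos\vartheta\in(0,1)$ for which $b_\vartheta$ has periodic points and all of them are hyperbolic. The set $\Le$ of ergodic frequencies consists of those for which $\theta/\pi$ is irrational.
\end{definition}

The two sets are disjoint, depend only on $M$, and $\La$ is open. Call $\alpha$ Diophantine if $|e^{\ii k\alpha}-1|\ge\kappa k^{-j}$ for some $\kappa,j>0$ and all $k\ge1$. We call $\lambda$ Diophantine if $2\theta$ is. We use three known facts about a smooth circle diffeomorphism $b$ with $\rot(b)=\alpha$.

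\begin{itemize}
\item[(C1)] If $\alpha$ is Diophantine, there is a smooth orientation preserving diffeomorphism $\Theta$ with $\Theta b\Theta^{-1}(y)=y+\alpha$ (Herman \cite{Herman}, Yoccoz \cite{Yoccoz}).
\item[(C2)] There are absolute constants $k_0$, $a\ge1$ and $C$ with the following property. If $0<\kappa<1$, $|e^{\ii k\alpha}-1|\ge\kappa k^{-2}$ for all $k\ge1$, and $\sigma=\|b-\mathrm{id}-\alpha\|_{C^{k_0}}\le\kappa^a/C$, then $\|\Theta'-1\|_\infty\le C\sigma\kappa^{-a}$ (the local conjugacy theorem \cite{Moser,Herman}).
\item[(C3)] If $\alpha/\pi$ is irrational, then $\limsup_{\tau\to0}(\rot(b+\tau)-\alpha)/\tau\ge1$ (Matsumoto \cite[Theorem 1]{Matsumoto}).
\end{itemize}

The next lemma is a variant of a theorem of Tsujii \cite{Tsujii}.

\begin{lemma}\label{lem:typical}
The set $\La\cup\Le$ has full measure in $(0,1)$. If $Z\subset\RR$ is a null set, then $\theta\notin Z$ for almost every $\lambda\in\Le$. The Diophantine frequencies are dense in $\Le$.
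\end{lemma}

\begin{proof}
For integers $j$ and $k\ge1$, the set $\{b_\vartheta^k(y)=y+2\pi j\}$ is locally a smooth graph $\vartheta=\vartheta(y)$. Its critical points are the nonhyperbolic periodic points. Sard's theorem gives the first claim.

There is $c_0>0$ such that $b_{\vartheta+\tau}\ge b_\vartheta+c_0\tau$ for $\tau>0$, with the reverse inequality for $\tau<0$. By (C3), the upper derivative of $\theta$ is positive at every ergodic frequency. But a monotone function has derivative zero almost everywhere on the preimage of a null set, and the second claim follows. Finally, $\theta$ is continuous and not constant near an ergodic frequency, so $2\theta$ takes Diophantine values arbitrarily close to it.
\end{proof}

We write $I_\delta(\lambda)=(\lambda-\delta,\lambda+\delta)$.

\begin{lemma}\label{lem:kam}
If $\lambda_0$ is Diophantine, then $|I_\delta(\lambda_0)\setminus\Le|=O(\delta^\infty)$ as $\delta\to0$.
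\end{lemma}

\begin{proof}
Let $\tau=\vartheta-\vartheta_0$. By (C1) we may assume that $b_{\vartheta_0}(y)=y+\alpha_0$. Suppose that $b_\vartheta(y)=y+\alpha(\tau)+\tau^jr(\tau,y)$ with $j\ge1$ and $r$ smooth. Solve $\varphi(y+\alpha_0)-\varphi(y)=\bar r-r(0,y)$, where $\bar r$ is the mean of $r(0,\cdot)$. Conjugation by $y+\tau^j\varphi(y)$ then raises $j$ by one and adds $\tau^j\bar r$ to $\alpha$. The first such step gives $\alpha'(0)>0$, so we may use $\alpha$ as the parameter. Thus, for any $j$, on an interval $I\ni\alpha_0$ of length $O(\delta)$ we can arrange that
\[
\|b_\alpha-\mathrm{id}-\alpha\|_{C^{k_0}}+\|\partial_\alpha b_\alpha-1\|_\infty=O(\delta^j).
\]
Let $\kappa=\delta^{j/2a}$, and let $I'$ be the set of $\alpha\in I$ for which $\rot(b_\alpha)$ satisfies the arithmetic condition in (C2). Since $\rot(b_\alpha)=\alpha+O(\delta^j)$, the image of $I'$ under $\rot$ has measure at least $|I|-O(\kappa)$. For $\alpha\in I'$ and $\alpha'\in I$, conjugating $b_{\alpha'}$ by the map $\Theta$ of $b_\alpha$ gives
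\[
|\rot(b_{\alpha'})-\rot(b_\alpha)|\le\|\Theta'\|_\infty\|b_{\alpha'}-b_\alpha\|_\infty\le(1+O(\delta^{j/2}))|\alpha'-\alpha| .
\]
Hence $|I\setminus I'|=O(\kappa)$, and $j$ was arbitrary.
\end{proof}

\section{Inertial modes and spectral type}\label{sec:main}

We can now state the main result. For a set $\Lambda$ we write $\pm\Lambda=\Lambda\cup(-\Lambda)$.

\begin{theorem}\label{thm:main}
Fix a planet satisfying (H1) and (H2), and an azimuthal number $m$.
\begin{enumerate}
\item For every $\Omega>0$, the absolutely continuous spectrum of $A$ is the closure of $\pm\La$. On $\pm\La$ the spectrum is absolutely continuous, apart from eigenvalues of finite multiplicity that do not accumulate in $\pm\La$. On the complement of $\pm\La$ it is singular.
\item For almost every $\Omega>0$, $A$ has no singular continuous spectrum, and on the complement of $\pm\La$ its spectrum is pure point. The eigenvalues in this complement with $0<|\lambda|<1$ form a dense subset of $\pm\Le$. They have finite multiplicity, and their eigenfunctions are smooth up to the boundary.
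\end{enumerate}
\end{theorem}

We record two consequences before giving the proof. They concern the whole energy space, with all $m$ together.

\begin{corollary}\label{cor:complete}
For almost every $\Omega$, the energy space has an orthonormal basis of normal modes if and only if $\La$ is empty. In particular, if $M$ is a ball or a spheroid, the normal modes are complete for almost every $\Omega$.
\end{corollary}

\begin{proof}
The first statement follows by summing over $m$. For a spheroid, a vertical stretch maps $D$ to a disc and each $b_\vartheta$ to a rotation, which has no hyperbolic periodic point.
\end{proof}

\begin{corollary}
For almost every $\Omega$, every solution $(v,p)=e^{2\ii\Omega tA}U$ of finite energy is the sum of a convergent series of normal modes and a solution for which $\|p(t)\|_K\to0$ as $t\to\pm\infty$.
\end{corollary}

\begin{proof}
The second summand is the absolutely continuous part. It tends weakly to zero and has spectral support in $[-1,1]$, so its component $p$ is bounded in $V$. Now use the compactness of $V\hookrightarrow K$.
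\end{proof}

\begin{remark}
Corollary~\ref{cor:complete} applies to truncated spherical polytropes of every positive index in the Cowling approximation. It also applies, with self-gravity and without truncation, to the polytrope of index one, $\rho_0=\sin(\pi|x|)/(\pi|x|)$, which is the usual model of Jupiter. We check (H2) for this model in Appendix~\ref{app}.
\end{remark}

\begin{remark}
The two types of spectrum can coexist. The set $\Le$ is never empty. The set $\La$ is nonempty as soon as some $b_\vartheta$ has both periodic and nonperiodic points, since $\theta/\pi$ is then constant and rational on an interval. For example, at $\vartheta=\pi/4$ the rays in a disc are rectangles. A small symmetric pair of bumps in general position opens some of them and leaves others closed.
\end{remark}

The proof rests on three propositions, which are proved in Sections~\ref{sec:barriers}--\ref{sec:mourre}. Let $E$ be the spectral resolution of $A$, and for $f\in K$ let $\nu_f(\cdot)=\|E(\cdot)(0,f)\|^2$. From now on $N$ denotes a large power of $2$. Constants in $\ON$ may depend on $\lambda$, $\Omega$ and the sequence under discussion.

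\begin{definition}\label{def:quasi}
A quasimode at $\lambda\in(0,1)$ is a sequence of smooth functions $p_N\in V$, defined for infinitely many $N$, such that for some $C$ and all $j$
\[
\|p_N\|_V=1,\quad\|T(\lambda)p_N\|_{V^*}=\ON,\quad\|p_N\|_K\ge N^{-C},\quad\|p_N\|_{C^j}\le C_jN^{C+2j}.
\]
It is full if it is defined for all large $N$.
\end{definition}

\begin{proposition}\label{prop:alt}
There is a Borel set $\Lambda_*\subset\Le$, independent of $\Omega$, with $|\Le\setminus\Lambda_*|=0$ and the following property. For every $\Omega$ and every $\lambda\in\Lambda_*$, either there is a full quasimode at $\lambda$, or
\begin{equation}\label{eq:thin}
\liminf_{\delta\to0}\delta^{-1}\nu_f(I_\delta(\lambda))=0\quad\text{for every smooth }f.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:rep}
For every $\Omega$, the set of $\lambda$ at which there is a full quasimode has measure zero. For almost every $\Omega$, every such $\lambda$ is an eigenvalue of $A$, and the eigenvalues in $\Lambda_*$ have finite multiplicity and smooth eigenfunctions.
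\end{proposition}

\begin{proposition}\label{prop:mourre}
For every $\Omega$, each $\lambda\in\La$ has a neighbourhood in which $A$ has no singular continuous spectrum and finitely many eigenvalues, counted with multiplicity.
\end{proposition}

We also need some elementary properties of the measures $\nu_f$.

\begin{lemma}\label{lem:measures}
Let $0<\Omega_1<\Omega_2$.
\begin{enumerate}
\item[(i)] If $Z\subset(0,1)$ is Borel and $\nu_f(Z)=0$ for a dense set of $f$, then $E(Z)=0$.
\item[(ii)] For Borel sets $Z$ in a fixed compact subinterval of $(0,1)$,
\[
\int_{\Omega_1}^{\Omega_2}\nu_f(Z)\dd\Omega\le C|Z|\,\|f\|_K^2 .
\]
\item[(iii)] For $\lambda\in(0,1)$ and small $\delta$ there is $f_\delta$ with $\|f_\delta\|_K\le C$ such that $\nu_{f_\delta}(I_\delta(\lambda))\ge\delta^4/C$ for all $\Omega\in[\Omega_1,\Omega_2]$. In particular, $[0,1]\subset\sigma(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
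(i) Every vector in $\Ran E(Z)$ has the form $(v,0)$, so $A$ acts on this invariant space as $R$. Then $A^3=A$ there, which forces $E(Z)=0$.

(ii) Let $\zeta=\lambda+\ii\delta$ with $\delta>0$. For $\im\xi>0$ put $p=(Q(\zeta)+\xi)^{-1}f$ and $F(\xi)=-\langle p,f\rangle_K$. Since $\im Q(\zeta)\ge0$, we have $\im F(\xi)\ge\im\xi\,\|p\|_K^2$, and hence $|F(\xi)|\le\|f\|_K^2/\im\xi$. Thus $F(\xi)=\int(r-\xi)^{-1}\dd\varpi(r)$ for a positive measure $\varpi$ of mass at most $\|f\|_K^2$, which does not depend on $\Omega$. With $\tau=4\Omega^2$, equation \eqref{eq:lift} gives
\[
\im\big\langle(A-\zeta)^{-1}(0,f),(0,f)\big\rangle=\tau\im F(\tau\zeta)=\int\frac{\tau^2\delta\dd\varpi(r)}{(r-\tau\lambda)^2+\tau^2\delta^2}.
\]
The integral of this over $4\Omega_1^2\le\tau\le4\Omega_2^2$ is at most $C\|f\|_K^2/\lambda$, uniformly in $\delta$. Stone's formula and Fatou's lemma give (ii) for open intervals, and outer regularity gives it for Borel sets.

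(iii) Let $k=\delta^{-2}$ and $p=a(s,z)e^{\ii k\ell^++\ii m\phi}$, where $a\ne0$ is smooth and supported away from the axis and the boundary. With $\xi=\nabla\ell^+$ and $e=-\ii\eps(R-\lambda)^{-1}\xi$ we have $e\cdot\xi=0$. Therefore
\[
v=\rho_0^{-1}\nabla\times\big(\ii\rho_0\,p\,|\xi|^{-2}\xi\times e\big)=kp\,e+O(1),\qquad\nabla^*v=0 .
\]
So $U=(v,p)$ satisfies $\|U\|\le Ck$ and $\|(A-\lambda)U\|\le C$. The vector $(v',p')=U-E(I_\delta(\lambda))U$ has graph norm at most $C/\delta$, whence $\|p'\|_V\le C/\delta$. Take $f_\delta=\mathcal Ep$. One integration by parts gives
\[
|\langle f_\delta,p'\rangle_K|=\Big|\int p\,\overline{p'}\dd\mu\Big|\le Ck^{-1}\|p'\|_V\le C\delta,
\]
while $\langle f_\delta,p\rangle_K$ is a positive constant. Thus $1/C\le|\langle E(I_\delta(\lambda))(0,f_\delta),U\rangle|\le Ck\,\nu_{f_\delta}(I_\delta(\lambda))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
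By Section~\ref{sec:system} it suffices to work in $(0,1)$. The set $Z_0=(0,1)\setminus(\La\cup\Lambda_*)$ is independent of $\Omega$, and it is null by Lemma~\ref{lem:typical}. Let $Z_1$ be a Borel set containing all $\lambda$ at which there is a full quasimode. A finite measure has positive lower density with respect to Lebesgue measure at almost all of its own points. Hence Proposition~\ref{prop:alt} gives $\nu_f(\Lambda_*\setminus Z_1)=0$ for smooth $f$, and Lemma~\ref{lem:measures}(i) gives
\begin{equation}\label{eq:carrier}
E\big((0,1)\setminus(\La\cup Z_0\cup Z_1)\big)=0 .
\end{equation}

For every $\Omega$ we can take $Z_1$ null by Proposition~\ref{prop:rep}, so the spectrum is singular off $\La$. The open set $\La$ lies in the spectrum by Lemma~\ref{lem:measures}(iii), and the singular spectrum is discrete in it by Proposition~\ref{prop:mourre}. This proves part 1.

For almost every $\Omega$ we can take $Z_1$ to be the countable set of eigenvalues. Moreover $E(Z_0)=0$ for almost every $\Omega$, by Lemma~\ref{lem:measures}(i) and (ii) applied to a countable dense set of $f$. So the spectrum in $(0,1)\setminus\La$ is pure point by \eqref{eq:carrier}, and its eigenvalues lie in $\Lambda_*$. Proposition~\ref{prop:rep} gives their finite multiplicity and the smoothness of the modes.

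It remains to prove density. Fix a Diophantine $\lambda_0$ and $\delta_0>0$. If $\Omega\in[\Omega_1,\Omega_2]$ is such that $E(I_{\delta_0}(\lambda_0)\cap\Le)=0$, then $\nu_{f_\delta}(I_\delta(\lambda_0)\setminus\Le)\ge\delta^4/C$ for all small $\delta$. By Lemma~\ref{lem:measures}(ii), the set of such $\Omega$ has measure at most $C\delta^{-4}|I_\delta(\lambda_0)\setminus\Le|$. This tends to zero by Lemma~\ref{lem:kam}. Thus $I_{\delta_0}(\lambda_0)\cap\Le$ contains an eigenvalue for almost every $\Omega$. We conclude by letting $\delta_0$ run through the positive rationals and $\lambda_0$ through a countable set of Diophantine frequencies dense in $\Le$.
\end{proof}

\section{Orthogonal polynomials and barriers}\label{sec:barriers}

In this section we prove Proposition~\ref{prop:alt}. We begin with a model on the unit ball $\BB$. Let $w=1-|x|^2$. If $\beta>0$, put
\[
K^\circ=L^2(w^{\beta-1}\mathrm dx),\qquad\|q\|_{V^\circ}^2=\int_\BB w^\beta|\nabla q|^2+\int_\BB w^{\beta-1}|q|^2 .
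\]
If $\beta=0$, put
\[
K^\circ=L^2(\BB)\oplus L^2(\partial\BB),\qquad\|q\|_{V^\circ}^2=\int_\BB|\nabla q|^2+\int_{\partial\BB}|q|^2 .
\]
Let $V^\circ$ be the completion of the smooth functions and $J:V^\circ\to K^\circ$ the injection. Any diffeomorphism $M\to\BB$ commuting with the rotations identifies $V,K$ with $V^\circ,K^\circ$, with equivalent norms. Let $Q^\circ(\zeta)$ be the bounded operator on $V^\circ$ with form $\int w^\beta\,\overline{\nabla q}\cdot(R-\zeta)^{-1}\nabla q$.

Let $\mathcal O_n^\alpha$ be the space of polynomials of degree at most $n$ that are orthogonal, for the weight $w^\alpha$, to all polynomials of degree less than $n$. Let $\mathcal Y_n$ be the space of homogeneous harmonic polynomials of degree $n$. Define
\[
\begin{aligned}
&V_n=K_n=\mathcal O_n^{\beta-1}&&(\beta>0),\\
&V_n=\mathcal Y_n\oplus w\,\mathcal O^1_{n-2},\qquad K_n=\mathcal O^0_n\oplus\mathcal Y_n|_{\partial\BB}&&(\beta=0).
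\end{aligned}
\]
For $\beta=0$, the $V_n$ are the Sobolev orthogonal polynomials of Xu \cite{Xu}. We write $J_n=J|_{V_n}$, and $\pi_n$ for the projection onto the $n$th summand of any graded space.

\begin{lemma}\label{lem:ball}
We have orthogonal decompositions $V^\circ=\bigoplus V_n$ and $K^\circ=\bigoplus K_n$. The operator $Q^\circ(\zeta)$ preserves each $V_n$, and $JV_n\subset K_{n-2}\oplus K_{n-1}\oplus K_n$. For $n\ge2$,
\[
\|J_n\|^2\le\frac Cn,\qquad\|J_n\|_{\rm HS}^2\le\frac{C\log n}{n},
\]
with $C$ independent of $m$. In particular $J$ is compact, also on the sum of all sectors.
\end{lemma}

\begin{proof}
We claim that $\nabla V_n\subset(\mathcal O^\beta_{n-1})^3$. For $\mathcal Y_n$ this follows from the orthogonality of spherical harmonics. Let $q\in\mathcal O_n^{\beta-1}$, or $q\in w\mathcal O^1_{n-2}$ if $\beta=0$. For a polynomial field $F$ of degree at most $n-2$,
\[
\int w^\beta\,\nabla q\cdot F=-\int w^{\beta-1}q\,(w\Div F-2\beta x\cdot F)=0 .
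\]
This proves the claim. The orthogonality of the $V_n$ follows, and so does their invariance, because $R$ is a constant matrix. They span all polynomials by a dimension count. The statement about $JV_n$ is immediate from the definitions.

For $q$ as above, $\int w^\beta|\nabla q|^2=\int w^{\beta-1}\bar q\,\mathcal Lq$ with $\mathcal L=-w\Delta+2\beta x\cdot\nabla$. The operator $\mathcal L$ is symmetric and does not raise degrees, so it preserves $\mathcal O_n^{\beta-1}$, respectively $w\mathcal O^1_{n-2}$. An element of this space is determined by its leading homogeneous part, on which $\mathcal L$ acts as $|x|^2\Delta+2\beta n$. On $|x|^{n-l}\mathcal Y_l$ this gives the eigenvalue
\[
(n-l)(n+l+1)+2\beta n .
\]
Here $n-l$ is even, $l\le n$, and $l\le n-2$ if $\beta=0$. Each $l$ occurs at most once in a sector. The reciprocals of these eigenvalues are $O(1/n)$ and their sum is $O(n^{-1}\log n)$. If $\beta=0$, we also use $\int|q|^2\le\int w^{-1}|q|^2$, and the fact that $\|Jq\|^2\le(2/n)\int|\nabla q|^2$ on $\mathcal Y_n$, which has dimension at most one in a sector.
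\end{proof}

Let $Q_n(\zeta)$ be the restriction of $Q^\circ(\zeta)$ to $V_n$. We call $n$ \emph{nonresonant} for $\tilde\lambda\in(0,1)$ if $Q_n(\tilde\lambda)$ is invertible and
\[
\|J_nQ_n(\tilde\lambda)^{-1}J_n^*\|\le n^{-1/4}.
\]

\begin{lemma}[Barriers]\label{lem:barrier}
For almost every $\tilde\lambda\in(0,1)$ and all large $N$, there is an integer $n_N$ such that all $n$ with $|n-n_N|\le N^{1/3}$ lie in $[N,2N]$ and are nonresonant.
\end{lemma}

\begin{proof}
The function $F_n(\zeta)=-J_nQ_n(\zeta)^{-1}J_n^*$ is rational, Hermitian on the real axis, and has nonnegative imaginary part in the upper half plane. Its poles $r_j$ lie in $[-1,1]$, and there are $O(\dim V_n)=O(n)$ of them. Hence
\[
F_n(\zeta)=F^{(0)}+\zeta F^{(1)}+\sum_j\frac{F_{n,j}}{r_j-\zeta},\qquad F^{(0)}=F^{(0)*},\quad F^{(1)},F_{n,j}\ge0 .
\]
Since $\im(R-\ii)^{-1}\ge\frac12$, we have $\|Q_n(\ii)^{-1}\|\le C$. By Lemma~\ref{lem:ball}, the trace norm of $F_n(\ii)$ is $O(n^{-1}\log n)$. Taking its imaginary and then its real part, we get
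\[
\tr F^{(1)}+\sum_j\tr F_{n,j}+\|F^{(0)}\|\le Cn^{-1}\log n .
\]
Remove from $(0,1)$ the $n^{-3}$-neighbourhoods of the points where $Q_n$ is singular. They have total length $O(n^{-2})$, and the integral of $\|F_n\|$ over the rest is $O(n^{-1}\log^2n)$. So $n$ is resonant on a set of measure $O(n^{-2/3})$.

It follows that the set of $\tilde\lambda$ with more than $N^{1/2}$ resonant $n\in[N,2N]$ has measure $O(N^{-1/6})$. This is summable over powers of $2$. The Borel--Cantelli lemma and the pigeonhole principle finish the proof.
\end{proof}

We define $\Lambda_*$ as the set of Diophantine $\lambda$ for which $\tilde\lambda=\cos\theta$ satisfies the conclusion of Lemma~\ref{lem:barrier}. It does not depend on $\Omega$, and $|\Le\setminus\Lambda_*|=0$ by Lemma~\ref{lem:typical}.

Call an operator $B$ between graded Hilbert spaces \emph{almost diagonal} if
\[
\|\pi_nB\pi_{n'}\|\le C_j(1+|n-n'|)^{-j}\quad\text{for all }j.
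\]
With $\mathcal N=\sum n\pi_n$, this means that $\tau\mapsto e^{\ii\tau\mathcal N}Be^{-\ii\tau\mathcal N}$ is smooth in norm. So the class is closed under products, adjoints and bounded inverses. Multiplication by a smooth function is almost diagonal on $L^2(w^\alpha\mathrm dx)$ and on $L^2(\partial\BB)$. Indeed, by Jackson's theorem the function is within $O(k^{-\infty})$ of a polynomial of degree $k$, and such a polynomial shifts $n$ by at most $k$. Likewise, a smooth function has rapidly decreasing components.

\begin{lemma}\label{lem:john}
Let $\lambda$ be Diophantine and $\tilde\lambda=\cos\theta$. There are a diffeomorphism $\chi:M\to\BB$ commuting with the rotations and a real, smooth, axisymmetric function $h$, such that $q=\mathcal Up:=e^h\,p\circ\chi^{-1}$ satisfies
\[
\|p\|_K^2=\langle B_1q,q\rangle_{K^\circ},\qquad T(\lambda)[p]=\langle\mathsf Tq,q\rangle_{V^\circ},\qquad\mathsf T=Q^\circ(\tilde\lambda)+J^*BJ,
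\]
with $B_1$ and $B$ almost diagonal on $K^\circ$.
\end{lemma}

\begin{proof}
\textbf{Step 1}: \textit{the diffeomorphism} (cf.\ \cite{John}). By (C1), a diffeomorphism $\Theta$ from $\partial D$ to the unit circle conjugates $b$ to $y\mapsto y+2\theta$. Since $\iota b\iota=b^{-1}$, the function $\Theta\iota\Theta^{-1}(y)+y$ is invariant under this irrational rotation, hence constant. After rotating $\Theta$ we may assume that it conjugates $\iota$ to $y\mapsto-y$, and so $\gamma$ to $y\mapsto2\theta-y$.

Let $\tilde\ell^\pm=\tilde z\pm\tilde s\tan\theta$ on the unit disc. Then $\tilde\ell^+\circ\Theta$ is $\gamma$-invariant, so it equals $F(\ell^+)$ with $F$ smooth. Both $\tilde\ell^+\circ\Theta$ and $\ell^+$ have nondegenerate critical points at the fixed points of $\gamma$, and no others. Hence $F'\ne0$ on the closed interval $\ell^+(D)$. Replacing $\Theta$ by $\Theta+\pi$ if necessary, we have $F'>0$. By symmetry $\tilde\ell^-\circ\Theta=F(\ell^-)$. Thus
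\[
\tilde\ell^+=F(\ell^+),\qquad\tilde\ell^-=F(\ell^-)
\]
defines a diffeomorphism that extends $\Theta$ and maps $D$ onto the disc. The functions $\tilde z$ and $\tilde s/s>0$ are smooth and even in $s$. So this map lifts to a diffeomorphism $\chi:M\to\BB$.

\textbf{Step 2}: \textit{the form $Q$.} The first term of \eqref{eq:S} is invariant under $\chi$, if $\varrho$ is transported as a function. The second changes by a potential, because
\[
\frac{F'(\ell^+)F'(\ell^-)}{(F(\ell^+)-F(\ell^-))^2}-\frac1{(\ell^+-\ell^-)^2}=\frac{\partial^2}{\partial\ell^+\partial\ell^-}\log\frac{F(\ell^+)-F(\ell^-)}{\ell^+-\ell^-}
\]
is smooth and even in $s$. Define $h$ by $\varrho\circ\chi^{-1}=k_{\tilde\lambda}\tilde s\,w^\beta e^{2h}$; it is smooth by (H1). Let $\Sigma$ be the real symmetric part of $(R-\tilde\lambda)^{-1}$. Up to a potential, $Q(\lambda)[p]$ now equals
\[
\int_\BB w^\beta\,\overline{(\nabla q-q\nabla h)}\cdot\Sigma(\nabla q-q\nabla h).
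\]
The cross term is $-\int w^\beta\,\Sigma\nabla h\cdot\nabla|q|^2$, and an integration by parts makes it a potential. As in Section~\ref{sec:system}, the antisymmetric part of $(R-\tilde\lambda)^{-1}$ also contributes only a potential. So $Q(\lambda)$ becomes $Q^\circ(\tilde\lambda)+J^*B_0J$, where $B_0$ is a smooth multiplier.

\textbf{Step 3}: \textit{the norm of $K$.} It remains to show that $\mathcal E$, transported by $\chi$, is almost diagonal. Then so is $B_1$, which is its inverse between two smooth multipliers, and we take $B=B_0+\eps^{-2}\lambda B_1$. The operator $\Pi_{\rm aff}$ has finite rank and is built from smooth functions, so we need only treat $\mathcal G$. Here $\beta$ is an integer.

The function $\Phi=\mathcal G\eta\in H^1(M)$ is characterized by
\[
\int_M\nabla\Phi\cdot\nabla\bar\varphi+\int_{\partial M}(\mathsf N\Phi)\bar\varphi=4\pi G\int\eta\bar\varphi\dd\mu\qquad(\varphi\in H^1(M)),
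\]
where $\mathsf N>0$ is the exterior Dirichlet-to-Neumann map, a pseudodifferential operator of order one. Transport the left side to $H^1(\BB)$, graded by the spaces $V_n$ for $\beta=0$. It defines a coercive operator $\mathsf L$, which we claim is almost diagonal. The volume term is a smooth matrix between two gradients, and the gradient shifts degrees by one. In the boundary term, the trace maps $V_n$ to $\mathcal Y_n$ and is bounded into $H^{1/2}(\partial\BB)$. On the sphere, $\mathcal N=(\frac14-\Delta_{\partial\BB})^{1/2}-\frac12$ is pseudodifferential of order one. So its iterated commutators with an operator of order one are bounded from $H^{1/2}$ to $H^{-1/2}$. This proves the claim.

Up to a smooth multiplier, $\mathcal G$ becomes $\mathsf j\,\mathsf L^{-1}\mathsf j^*$, where $\mathsf j:H^1(\BB)\to K^\circ$ is the injection. For $\beta=0$ we have $\mathsf j=J$. For $\beta\ge1$ the weight $w^{\beta-1}$ is a polynomial, so $\mathsf j$ shifts degrees by at most $2\beta$. In both cases $\mathsf j$ is almost diagonal.
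\end{proof}

Fix $\lambda\in\Lambda_*$, and let $\Pi_N=\sum_{n\le n_N}\pi_n$ on $V^\circ$. The next lemma says that a solution can be cut inside a barrier at negligible cost.

\begin{lemma}\label{lem:cut}
Let $q_N\in V^\circ$ with $\|q_N\|\le N^C$. Suppose that, uniformly for $|n-n_N|\le N^{1/3}$, either $\pi_nq_N=0$ or $\pi_n\mathsf Tq_N=\ON$. Then $[\mathsf T,\Pi_N]q_N=\ON$.
\end{lemma}

\begin{proof}
Put $a_n=\|J\pi_nq_N\|$. We have
\[
Q_n(\tilde\lambda)\pi_nq_N=\pi_n\mathsf Tq_N-J_n^*BJq_N .
\]
By \eqref{eq:markov}, $J_n^*$ has a right inverse of polynomially bounded norm. So $\|J_nQ_n(\tilde\lambda)^{-1}\|$ is polynomially bounded for nonresonant $n$. For $|n-n_N|\le N^{1/3}$ we therefore obtain
\[
a_n\le N^{-1/4}\sum_{n'}\kappa(n-n')\,a_{n'}+\ON,
\]
where $\kappa$ is a fixed rapidly decreasing sequence. The terms with $|n-n'|>N^{1/4}$ contribute $\ON$. Let $\mathsf a_j$ be the maximum of $a_n$ over $|n-n_N|\le N^{1/3}-jN^{1/4}$. Then $\mathsf a_{j+1}\le CN^{-1/4}\mathsf a_j+\ON$. Iterating any fixed number of times gives $a_n=\ON$ for $|n-n_N|\le\frac12N^{1/3}$.

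Since $Q^\circ$ commutes with $\Pi_N$, the norm of $[\mathsf T,\Pi_N]q_N$ is at most $C\sum\kappa(n-n')a_{n'}$, summed over $n$ and $n'$ on opposite sides of the cut. In each term either $a_{n'}=\ON$ or $|n-n'|\ge\frac12N^{1/3}$. The sum is thus $\ON$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alt}]
Let $\sigma_N$ be the smallest singular value of $\mathsf T_N=\Pi_N\mathsf T\Pi_N$ on $\Ran\Pi_N$.

Suppose first that $\sigma_N=\ON$. Choose unit vectors $q_N\in\Ran\Pi_N$ with $\mathsf T_Nq_N=\ON$. Then $\mathsf Tq_N=\ON$ by Lemma~\ref{lem:cut}. Each $q_N$ is a polynomial of degree at most $2N$. By \eqref{eq:markov}, the normalized functions $\mathcal U^{-1}q_N$ form a full quasimode.

Otherwise there is $C_1\ge1$ with $\sigma_N\ge N^{-C_1}$ for infinitely many $N$. A smooth $f$, regarded as an element of $V^*$, corresponds to $\tilde f=J^*B_1\mathcal Uf\in V^\circ$, which has rapidly decreasing components. Let $q_N=\mathsf T_N^{-1}\Pi_N\tilde f$. Lemma~\ref{lem:cut} gives $\mathsf Tq_N=\tilde f+\ON$. Thus $p_N=\mathcal U^{-1}q_N$ satisfies
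\[
\|p_N\|_V\le CN^{C_1},\qquad T(\lambda)p_N=f+\ON\ \text{ in }V^* .
\]
Pair \eqref{eq:lift}, for $p=p_N$ and $\zeta=\lambda$, with $Y=E(I_\delta(\lambda))(0,f)$. Since $\|Y\|_{\mathcal F}\le C\|Y\|$ and $\|(A-\lambda)Y\|\le\delta\|Y\|$, we find
\[
\|Y\|^2=\langle(0,f),Y\rangle\le\big(C\delta N^{C_1}+\ON\big)\|Y\| .
\]
With $\delta=N^{-3C_1}$ this gives $\nu_f(I_\delta(\lambda))\le C\delta^{4/3}$, and \eqref{eq:thin} follows.
\end{proof}

\section{Level repulsion and existence of modes}\label{sec:repulsion}

For $0\ne p\in V$, the fraction of the energy of $U_\lambda(p)$ that is potential energy is
\begin{equation}\label{eq:fraction}
\mathfrak e(p)=\frac{\|p\|_K^2}{\|U_\lambda(p)\|^2},\qquad\text{and}\qquad C^{-1}\frac{\|p\|_K^2}{\|p\|_V^2}\le\mathfrak e(p)\le C\frac{\|p\|_K^2}{\|p\|_V^2}.
\end{equation}
It is proportional to the speed at which an eigenvalue moves with $\eps$. Levels with different speeds stay close only for a small set of $\eps$, and the following lemma makes this precise. Its exceptional set does not depend on $\lambda$.

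\begin{lemma}\label{lem:speed}
For almost every $\Omega$ the following holds. If $p_N$ and $p_N'$ are quasimodes at the same $\lambda\in(0,1)$, defined for the same $N$, then
\[
\mathfrak e(p_N)-\mathfrak e(p'_N)=\ON .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}: \textit{reduction to matrices.} Let $\mathcal H_N\subset\mathcal H$ consist of the pairs $(v,p)$ that are polynomials on $M$ of degree at most $N^3$. This space depends on neither $\lambda$ nor $\eps$. The form of $A$ restricted to it is a Hermitian matrix $A_N=R_N+\eps D_N$, where $\langle D_NU,U\rangle=2\re\langle\nabla p,v\rangle_H$. Both $r_N=\dim\mathcal H_N$ and $\|D_N\|$ are polynomially bounded in $N$, by \eqref{eq:markov}.

Let $p_N$ be a quasimode. By Jackson's theorem, for every $j$ it can be approximated in $C^1$ by a polynomial of degree $N^3$ with error $C_jN^{C+2j}N^{-3(j-1)}$. So the best approximation $\hat p_N$, which we may take in our sector, has error $\ON$. Let $U_N\in\mathcal H_N$ be $U_\lambda(\hat p_N)$ divided by its norm. From \eqref{eq:lift} and \eqref{eq:markov},
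\begin{equation}\label{eq:galerkin}
(A_N-\lambda)U_N=\ON .
\end{equation}
Since $Q(\lambda)[\hat p_N]=-\eps^{-2}\lambda\|\hat p_N\|_K^2+\ON$, we also have
\begin{equation}\label{eq:speed}
\langle D_NU_N,U_N\rangle=\frac{-2\eps\,Q(\lambda)[\hat p_N]}{\|U_\lambda(\hat p_N)\|^2}=\frac{2\lambda}{\eps}\,\mathfrak e(p_N)+\ON .
\end{equation}

\textbf{Step 2}: \textit{a convexity estimate.} On $\mathcal H_N\otimes\mathcal H_N$ put
\[
\mathbf A=A_N\otimes1-1\otimes A_N,\qquad\mathbf D=\partial_\eps\mathbf A=D_N\otimes1-1\otimes D_N .
\]
For $\delta>0$ let $\mathbf P_\delta$ be the spectral projection of $\mathbf A$ onto $[-\delta,\delta]$. Let $\varphi(x)=(x^2+\delta^2)^{1/2}$ and $\Phi(\eps)=\tr\varphi(\mathbf A)$. Then
\[
|\Phi'|=|\tr(\varphi'(\mathbf A)\mathbf D)|\le2r_N^2\|D_N\| .
\]
In an orthonormal eigenbasis of $\mathbf A$, with eigenvalues $x_a$,
\[
\Phi''=\sum_{a,a'}\frac{\varphi'(x_a)-\varphi'(x_{a'})}{x_a-x_{a'}}\,|\mathbf D_{aa'}|^2\ge\frac1{3\delta}\|\mathbf P_\delta\mathbf D\mathbf P_\delta\|^2 .
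\]
Here the quotient means $\varphi''(x_a)$ if $x_a=x_{a'}$. We used that $\varphi$ is convex and that $\varphi''\ge1/(3\delta)$ on $[-\delta,\delta]$. Integrating,
\[
\int_\RR\|\mathbf P_\delta\mathbf D\mathbf P_\delta\|^2\dd\eps\le12\,\delta\,r_N^2\|D_N\|\le\delta N^{C_2}
\]
with a fixed $C_2$. By the Borel--Cantelli lemma, almost every $\eps$ has the following property: for every integer $j$ and all large $N$,
\begin{equation}\label{eq:goodeps}
\|\mathbf P_\delta\mathbf D\mathbf P_\delta\|^2\le N^{C_2+1-j}\qquad\text{for }\delta=N^{-j}.
\end{equation}

\textbf{Step 3}: \textit{conclusion.} Fix such an $\eps$. Let $U_N$ and $U_N'$ come from the two quasimodes, and let $Y=U_N\otimes U'_N$. By \eqref{eq:galerkin}, $\mathbf AY=\ON$. Hence $(1-\mathbf P_\delta)Y=\ON$ for $\delta=N^{-j}$ and each fixed $j$. Now \eqref{eq:goodeps} gives
\[
|\langle D_NU_N,U_N\rangle-\langle D_NU'_N,U'_N\rangle|=|\langle\mathbf DY,Y\rangle|\le N^{(C_2+1-j)/2}+\ON .
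\]
As $j$ is arbitrary, \eqref{eq:speed} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
For any $\Omega$, a full quasimode at $\lambda$ gives $\operatorname{dist}(\lambda,\sigma(A_N))\le1/(Nr_N)$ for all large $N$, by \eqref{eq:galerkin}. For each $N$ this condition defines a set of measure at most $2/N$. The first statement follows.

Now take $\Omega$ as in Lemma~\ref{lem:speed}, and let $p_N$ be a full quasimode at $\lambda$. Then $N\mapsto p_{N/2}$ is also a quasimode, so $\mathfrak e(p_N)-\mathfrak e(p_{N/2})=\ON$. Summing over the powers of $2$ gives a limit $\mathfrak e_\infty$ with
\[
\mathfrak e(p_N)=\mathfrak e_\infty+\ON .
\]
By Definition~\ref{def:quasi} and \eqref{eq:fraction}, $\mathfrak e(p_N)$ is bounded below by a fixed negative power of $N$. Therefore $\mathfrak e_\infty>0$, and $\|p_N\|_K$ stays away from zero. A subsequence converges weakly in $V$ and strongly in $K$ to some $p\ne0$ with $T(\lambda)p=0$. By \eqref{eq:lift}, $U_\lambda(p)$ is an eigenfunction of $A$.

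Finally, let $\lambda\in\Lambda_*$ be an eigenvalue. Every eigenfunction has the form $U_\lambda(p)$, where $q=\mathcal Up$ satisfies $\mathsf Tq=0$. By Lemma~\ref{lem:cut}, $\mathsf T\Pi_Nq=\ON$. So the normalized functions $\mathcal U^{-1}\Pi_Nq$ form a quasimode, along which $\mathfrak e$ tends to $\mathfrak e(p)>0$. By Lemma~\ref{lem:speed}, $\mathfrak e(p)$ is the same for all eigenfunctions with eigenvalue $\lambda$. The compact injection $V\hookrightarrow K$ is thus bounded below on $\ker T(\lambda)$, which must have finite dimension.

The pieces $q'_N=(\Pi_N-\Pi_{N/2})q$ also satisfy $\mathsf Tq'_N=\ON$. Suppose that $\|q'_N\|\ge N^{-C}$ for some $C$ and infinitely many $N$. After normalization they give a quasimode, along which $\mathfrak e\to0$ by Lemma~\ref{lem:ball}. This contradicts Lemma~\ref{lem:speed}. Hence $q'_N=\ON$. As $q'_N$ has degree at most $2N$, \eqref{eq:markov} shows that $q$ is smooth, and so is $U_\lambda(p)$.
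\end{proof}

\section{Attractors and absolutely continuous spectrum}\label{sec:mourre}

It remains to prove Proposition~\ref{prop:mourre}. Fix $\lambda\in\La$. We first construct a vector field on $\partial D$ from the dynamics and extend it by interpolation along the rays (cf.\ \cite[Section 2]{JW}).

\begin{lemma}\label{lem:field}
There are smooth functions $f_0$ and $f_1>0$ on $\ell^+(D)$ such that the vector field $X$ defined by
\[
X\ell^\pm=f_0(\ell^\pm)+f_1(\ell^\pm)\,\ell^\mp
\]
is tangent to $\partial D$.
\end{lemma}

\begin{proof}
Let $Y_j=(b^j)^*\partial_y=\partial_y/(b^j)'$. Then $b^*Y_j=Y_{j+1}$ and $\iota^*Y_j=-Y_{-j}$. As $j\to+\infty$, $(b^j)'\to0$ uniformly outside any neighbourhood of the repelling periodic points. As $j\to-\infty$, the same holds outside any neighbourhood of the attracting ones. Therefore $Y=\sum_{j=1}^k(Y_j-Y_{-j})$ satisfies $\iota^*Y=Y$ and, for large $k$,
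\[
b^*Y-Y=Y_{k+1}+Y_{-k}-Y_1-Y_0>0 .
\]
It follows that $\gamma^*Y-Y=\iota^*(b^*Y-Y)$ vanishes nowhere. On $\partial D$ define
\[
f_1=\frac{Y\ell^+-(Y\ell^+)\circ\gamma}{\ell^--\ell^-\circ\gamma}=\frac{(Y-\gamma^*Y)\ell^+}{\ell^--\ell^-\circ\gamma},\qquad f_0=Y\ell^+-f_1\ell^- .
\]
The numerator and the denominator vanish only at the two fixed points of $\gamma$, and the zeros are simple. So $f_1$ is smooth and nowhere zero. Changing the sign of $Y$ if necessary, we have $f_1>0$. Both $f_0$ and $f_1$ are $\gamma$-invariant, hence smooth functions of $\ell^+$. On $\partial D$ we have $X\ell^+=Y\ell^+$ by construction, and $X\ell^-=Y\ell^-$ by symmetry. Thus $X=Y$ there.
\end{proof}

The field $X$ is invariant under $s\mapsto-s$, so it defines a smooth axisymmetric field on $M$, tangent to $\partial M$. The function $\psi=X\varrho/(2\varrho)$ is smooth on $M$, because $Xs/s$ and $Xd/d$ are. Let
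\[
W_\tau=e^{\tau(X+\psi)}
\]
act on scalars and on the Cartesian components of vectors. It is composition with the flow $\varphi_\tau$ of $X$, followed by a smooth multiplier. It is a strongly continuous group on $\mathcal H$ and preserves $\mathcal F$.

We use Mourre's theorem in the following form \cite[Corollary 7.2.11 and Theorem 7.4.2]{ABG}. Let $A$ and $\mathcal D$ be self-adjoint, with $\sigma(A)\ne\RR$, and suppose that the first two commutators of $(A-\ii)^{-1}$ with $\mathcal D$ are bounded. Suppose that, on an open interval $I$,
\begin{equation}\label{eq:mourre}
E(I)[A,\ii\mathcal D]E(I)\ge c_0E(I)+\text{a compact operator},\qquad c_0>0 .
\end{equation}
Then $A$ has no singular continuous spectrum in $I$, and finitely many eigenvalues, counted with multiplicity, in each compact subinterval.

\begin{proof}[Proof of Proposition~\ref{prop:mourre}]
\textbf{Step 1}: \textit{the conjugate operator.} The families
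\[
\Gamma_\tau=W_\tau^*W_\tau:\mathcal H\to\mathcal H,\qquad A_\tau=W_\tau^*AW_\tau:\mathcal F\to\mathcal F^*
\]
are smooth in norm. For the local terms this follows by changing variables, since $d\circ\varphi_\tau/d$ is smooth and positive. For the nonlocal term it is enough that $W_{-\tau}\mathcal EW_\tau$ be smooth. This holds because all $\tau$-derivatives of $|\varphi_\tau(x)-\varphi_\tau(x')|^{-1}$ are $O(|x-x'|^{-1})$.

Let $\mathcal X$ be the generator of $W_\tau$, and let a dot denote the derivative at $\tau=0$. From $W_\tau^*=\Gamma_\tau W_{-\tau}$ we get $\mathcal X^*=\dot\Gamma-\mathcal X$, with equal domains. So $\mathcal D=-\ii(\mathcal X-\frac12\dot\Gamma)$ is self-adjoint.

The bounded operators $Z$ for which $W_{-\tau}ZW_\tau$ is smooth in norm form an algebra, which is stable under $[\,\cdot\,,\mathcal X]$. It contains $\dot\Gamma$ and $(A-\ii)^{-1}$, since
\[
W_{-\tau}\dot\Gamma W_\tau=\Gamma_\tau^{-1}\partial_\tau\Gamma_\tau,\qquad W_{-\tau}(A-\ii)^{-1}W_\tau=(A_\tau-\ii\Gamma_\tau)^{-1}\Gamma_\tau .
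\]
Hence all iterated commutators of $(A-\ii)^{-1}$ with $\mathcal D$ are bounded. Differentiating the last identity gives $[A,\ii\mathcal D]=\dot A-\frac12(\dot\Gamma A+A\dot\Gamma)$ as forms on $D(A)$. That is,
\begin{equation}\label{eq:comm}
\langle[A,\ii\mathcal D]U,U\rangle=\partial_\tau\big\langle(A-\lambda)W_\tau U,W_\tau U\big\rangle\big|_{\tau=0}-\re\langle(A-\lambda)U,\dot\Gamma U\rangle .
\end{equation}

\textbf{Step 2}: \textit{the variation of $T(\lambda)$.} Let $p=Pe^{\ii m\phi}$ be smooth, so that $\dot P=(X+\psi)P$. With $\Div$ the divergence in the $(\ell^+,\ell^-)$ plane, the derivative of $\re P_+\overline{P_-}$ is
\[
(X+\Div X+2\psi)\re P_+\overline{P_-}+f_1(\ell^+)|P_+|^2+f_1(\ell^-)|P_-|^2+O(|P|\,|\nabla P|).
\]
For any function $\Phi$ we have $\varrho(X+\Div X+2\psi)\Phi=\Div(\varrho\Phi X)$. This integrates to zero, because $X$ is tangent to $\partial D$ and to the axis. Applying this to both terms of \eqref{eq:S}, we obtain
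\begin{multline*}
-\dot S=\int\Big(f_1(\ell^+)|P_+|^2+f_1(\ell^-)|P_-|^2+\Big(\Div X-\frac{2Xs}s\Big)\frac{m^2|P|^2}{(\ell^+-\ell^-)^2}\Big)\varrho\dd\ell^+\mathrm d\ell^-\\
+O(\|p\|_V\|p\|_K).
\end{multline*}
On the axis, where $\ell^\pm=z$, we have $\Div X=2(f_0'+zf_1')$ and $Xs/s=f_0'+zf_1'-f_1$. By evenness in $s$,
\[
\Div X-2Xs/s=f_1(\ell^+)+f_1(\ell^-)+O(s^2).
\]
The variations of a potential and of $\|p\|_K^2$ are $O(\|p\|_K^2)$. Since $f_1>0$, there is $c_1>0$ with
\begin{equation}\label{eq:positive}
-\partial_\tau T(\lambda)[W_\tau p]\big|_{\tau=0}\ge c_1\|p\|_V^2-C\|p\|_K^2 .
\end{equation}
By density this holds for all $p\in V$.

\textbf{Step 3}: \textit{the estimate.} For $U=(v,p)\in\mathcal F$ put $r=v+\eps(R-\lambda)^{-1}\nabla p$. Completing the square,
\begin{equation}\label{eq:square}
\langle(A-\lambda)U,U\rangle=\langle(R-\lambda)r,r\rangle_H-\eps^2T(\lambda)[p].
\end{equation}
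Let $U\in\Ran E(I_\delta(\lambda))$. As $(R-\lambda)r$ is the first component of $(A-\lambda)U$, we have $\|r\|_H\le C\delta\|U\|$. For small $\delta$ it follows that $\|p\|_V$ and $\|U\|$ are comparable.

Replacing $U$ by $W_\tau U$ replaces $r$ by $W_\tau\big(v+\eps(R-\lambda)^{-1}W_{-\tau}\nabla W_\tau p\big)$. So the derivative of the first term on the right of \eqref{eq:square} is $O(\|r\|_H^2+\|r\|_H\|p\|_V)=O(\delta)\|U\|^2$. The last term of \eqref{eq:comm} is also $O(\delta)\|U\|^2$. For small $\delta$, \eqref{eq:positive} therefore gives
\[
\langle[A,\ii\mathcal D]U,U\rangle\ge c_0\|U\|^2-C\|p\|_K^2 .
\]
The map $U\mapsto p\in K$ is compact on $\Ran E(I_\delta(\lambda))$. This proves \eqref{eq:mourre}, and Mourre's theorem applies.
\end{proof}

\section{Discussion}

We have shown that the shape of a neutrally buoyant planet determines its absolutely continuous spectrum. The density, the sound speed and self-gravity play no part in it. For almost every rotation rate everything else is a sum of normal modes. These modes do not sit at the frequencies of periodic rays, as they do for the planar equation in an ellipse \cite{CL}. They are found at ergodic frequencies, where the planar equation has none.

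Part 1 of Theorem~\ref{thm:main} holds for every $\Omega$, and so applies to a self-consistent equilibrium at its own rotation rate. Part 2 varies $\Omega$ in the Coriolis term only. It does not decide whether a planet has singular continuous spectrum at one prescribed rate, and it does not cover the anelastic limit $\Omega\to0$. We do not know whether the exceptional set of rates can be nonempty.

Three extensions remain open. An untruncated polytrope of noninteger index has only finitely many derivatives at the surface and does not satisfy (H1). A solid core creates glancing rays. A nonzero Brunt--V\"ais\"al\"a frequency bends the rays and can produce turning surfaces. Lemma~\ref{lem:speed} uses no information about the rays, so the main task in each case is to find a substitute for the barriers.

\appendix

\section{Translations and secular stability}\label{app}

We check that the term $C_0\Pi_{\rm aff}$ in $\mathcal E$ does not change the physical motions. Here all sectors are taken together. In a self-gravitating equilibrium, $g_0'=-\nabla(\Phi_0+\Psi)$. The function $\Phi_0$ is the Newtonian potential of $\rho_0$, and $\Psi$ is a quadratic polynomial: the centrifugal potential of the background, or zero for a spherical model.

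A constant displacement $e$ has $\eta_e=-e\cdot g_0'$. The second identity in \eqref{eq:system} gives $\mathcal G\eta_e=e\cdot\nabla\Phi_0$. Hence $(1-\mathcal G)\eta_e=e\cdot\nabla\Psi$ is affine, and so is $\nabla^*e=\mathcal E\eta_e$. The seven-dimensional space of pairs consisting of a constant vector and an affine function is therefore invariant under $A$. Its orthogonal complement is also invariant, and is given by
\[
\int_M\rho_0v\dd x=0,\qquad\Pi_{\rm aff}\eta=0 .
\]
These are the perturbations with no net momentum that preserve the mass and the centre of mass. For them $\mathcal E\eta=(1-\mathcal G)\eta$, so $A$ generates exactly the system \eqref{eq:system}. Theorem~\ref{thm:main} and its corollaries pass to this invariant subspace of finite codimension.

Finally we verify (H2) for the polytrope of index one on the unit ball. There $\mu$ is a constant multiple of Lebesgue measure and $\mathcal G=\pi^2(-\Delta)^{-1}$. On spherical harmonics of degree $l$, the eigenvalues of $\mathcal G$ are $\pi^2/k^2$, where $k$ runs over the positive zeros of the spherical Bessel function $j_{l-1}$. So $1-\mathcal G$ has one negative eigenvalue, from $l=0$ and $k=\pi/2$. Its kernel comes from $l=1$ and $k=\pi$, and is spanned by the $\partial_j\rho_0$.

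By hydrostatic balance, $(1-\mathcal G)\rho_0$ is a negative constant. Thus $\rho_0$ is a negative direction, and its complement with respect to the form of $1-\mathcal G$ consists of the functions of mean zero. On these the form is nonnegative and vanishes only on the kernel. No nonzero element of the kernel is orthogonal to all the coordinate functions. Since $\mathcal G$ is compact, (H2) follows.

\end{document}
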